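# A Quasi-Polynomial Kernel for Hitting Arbitrary Connected Minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** In $\mathcal F$-Minor-Free Deletion we ask whether $k$ vertices can be removed from a graph so that no member of $\mathcal F$ remains as a minor. The problem has a polynomial kernel when $\mathcal F$ contains a planar graph [Fomin, Lokshtanov, Misra, and Saurabh, FOCS'12]. For $\mathcal F=\{K_5,K_{3,3}\}$ it has a polynomial kernel that loses a constant factor [Jansen and Włodarczyk, STOC'22]. For general $\mathcal F$, the best published bound is exponential in a polynomial of $k$.

We give an exact kernel of size $k^{O(\log k)}$ for every finite family $\mathcal F$ of connected graphs. This covers deletion to $K_t$-minor-free graphs for every $t$, and to every minor-closed class that is closed under disjoint union. The main step finds a large region in which every optimal solution, after tie-breaking, consists of a constant number of cheapest paths and single vertices.

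## 1 Introduction

**Background and motivation.** A kernelization is a polynomial-time algorithm that replaces an instance $(G,k)$ by an equivalent one whose size is bounded in terms of $k$. Fomin et al. [9] obtained polynomial kernels for $\mathcal F$-Minor-Free Deletion whenever $\mathcal F$ contains a planar graph, and asked about the remaining families. Their method needs the target graphs to have bounded treewidth, which fails for all of those families.

Jansen and Włodarczyk [14] crossed this line for planar target graphs, at the price of a factor $510$. They asked for exact solution preservers, and whether the Robertson–Seymour decomposition could extend their approach to other excluded minors. Sharma and Włodarczyk [23] list a polynomial kernel as open even for planar targets. For general $\mathcal F$, the only bound we know in the literature is $2^{k^{O(1)}}$, which follows from the algorithm of Sau, Stamoulis, and Thilikos [22].

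**Our contribution.**

**Theorem 1.1.** *Let $\mathcal F$ be a finite family of connected graphs. There is an algorithm that transforms an instance $(G,k)$ of $\mathcal F$-Minor-Free Deletion into an equivalent instance of size $k^{O(\log k)}$. It is always correct and runs in expected polynomial time.*

Randomness is used only to find a grid minor [3]. The theorem does not settle whether polynomial kernels exist, and it does not cover disconnected forbidden minors.

**Techniques.** We follow the plan of [14]: bound the treewidth, cut the graph into pieces, mark a solution preserver in each piece, and compress the rest. The difficulty lies in marking. With apices and vortices present, an optimal solution may isolate many special places and leave cuts almost closed. Even a part with a small interface then poses an optimization problem with no evident efficient solution.

We locate a region where this cannot happen. Two counting lemmas drive the search. The first says that of any three paths leaving a typical region, two come close to each other. The second says that parts of the graph in which the solution avoids some pattern do not reach a typical region.

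**Related work.** Sparsifying a planar graph relative to its boundary goes back to Pilipczuk et al. [18] and Jansen et al. [13]. Quasi-polynomial kernels for Multiway Cut were obtained by matroid methods [24, 7], with size $k^{O(\log k)}$ in [7]. Our rerouting lemmas adapt the linkage combing and homogeneous walls of [1, 10, 22]; polynomial bounds for homogeneous walls appear in [11]. Section 5 adapts near-protrusions [9]. Keeping only a maximum linkage in a long tube is an idea of [13, 14], and our rooms resemble the inseparable parts of [14].

**Organization.** Section 2 is an outline and Section 3 contains the definitions. Sections 4–8 carry out the steps, which Section 9 combines. Section 10 proves the rerouting criteria.

## 2 Outline

After reducing the treewidth, we split the graph into polynomially many pieces that exclude a fixed minor. The structure theorem turns each piece into triangulated discs with short boundary. Deleted vertices form paths in such a disc that no forbidden subdivision can cross.

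We maintain a set $Z$ that contains the cheapest solution, whatever graph is attached to the piece. If $Z$ is large, we find many nested discs that all realize the same bounded-size patterns. A solution misses most of them. A region that is well connected to a missed disc can absorb neighboring territory without creating a forbidden minor.

This exchange argument and the two counting lemmas lead to a disc where the solution is one path and $O(1)$ further vertices. A second exchange argument, which loses nothing, shows that the path is piecewise cheapest. We then enumerate all candidates and keep the cheapest of each type. This shrinks $Z$.

## 3 Preliminaries

Fix $\mathcal F$. We assume that it is non-empty and that its members have edges, as otherwise the problem is trivial. Hidden constants depend on $\mathcal F$. A graph has an $\mathcal F$-minor exactly when it contains a subdivision of one of finitely many connected graphs. We call such a subgraph an *obstruction*. Fix $h$ such that $K_h$ contains one.

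**Pieces and preservers.** A *piece* is a $K_{2h}$-minor-free graph $G$ with a set $T$ of terminals such that $G-T$ has no obstruction. A *scenario* is a set $T_0\subseteq T$ together with a graph $G^\circ$ that meets $G$ only in $T$. A *solution* is a set $S$ with $T_0\subseteq S\subseteq V(G)$ such that $(G\cup G^\circ)-S$ has no obstruction.

Two pieces on $T$ are *equivalent* if in every scenario their optima agree or both exceed $k$. A *preserver* is a set $Z\supseteq T$ that contains an optimal solution for every scenario of optimum at most $k$.

The *folio* of a graph with $O(1)$ roots lists its rooted topological minors up to a suitable constant size. It takes $O(1)$ values and is computable in polynomial time [19]. Subgraphs attached through their roots and having equal folios are interchangeable with respect to obstructions and $K_{2h}$-minors.

**Layouts.** A *layout* describes a part of a graph by the following data.

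- A set $A$ of *apices*, which may have neighbors anywhere.
- *Real* vertices, placed on a surface.
- *Flaps*, which are subgraphs occupying internally disjoint discs with one, two, or three real vertices on the boundary.
- *Vortices*, which are subgraphs occupying discs with real vertices $v_1,\dots,v_r$ on the boundary. Each has a path decomposition into bags $X_i\ni v_i$ of size $O(1)$.

Flaps and vortices share only real vertices. Every other edge at the described part has an apex or a terminal as an end. After splitting flaps, any two real vertices of a flap are joined in it by a path avoiding the third. Components attached only to apices are left outside the layout.

The graph $P$ consists of the real vertices and, for each pair in a flap, a *virtual* node adjacent to both. A flap with one real vertex gets a pendant virtual node. Insert a *dummy* node between consecutive real vertices of each vortex. Treat each component separately, embedded cellularly, and put a node in every face, adjacent to all its corners. The result is a triangulation $R$.

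Vertices are *located* at nodes of $R$. A real vertex is located at itself, and a vortex vertex at some $v_i$ whose bag contains it. The inner vertices of a flap are located at its virtual node, or at its central face if it has three real vertices. The graph *inside* a disc of $R$ includes only those vortex vertices whose bags all belong to the disc.

Given a solution $S$, the following nodes are *dead*: faces, dummies, real vertices in $S$, and virtual nodes whose pair is disconnected by the inner vertices of the flap that lie in $S$. All other nodes are *live*. The *weight* of a node set is its number of live nodes. Its *mass* is the number of vertices of $S$ located in it.

**Observation 3.1.** *A path of weight $a$ and mass $\mu$ through $O(1)$ vortex faces has length $O(a+\mu+1)$.*

Indeed, faces are pairwise non-adjacent. A dummy on the path is next to a real vertex or a vortex face. A dead virtual node is next to a real vertex, or its damaged flap is located on the path.

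A flap is *active* for an obstruction $M$ if it contains an edge of $M$ at a branch vertex, or an end of an edge of $M$ to an apex. At most one path of $M$ crosses any other flap, and we draw that passage through a virtual node. Conversely, disjoint live paths lift to disjoint paths avoiding $S$, after shortcuts inside flaps. We therefore draw and reroute obstructions in $R$, keeping new paths off the active flaps.

To *fill* a path, delete its real vertices, a real neighbor of each of its live virtual nodes, and the two bags at each passage through a vortex. This costs its weight plus $O(1)$ per vortex. Afterwards no obstruction crosses the path.

We often use planar duality. In a triangulated rectangle, the maximum number of disjoint live paths between two opposite sides equals the minimum weight of a path between the other two sides. The analogous statements hold in an annulus.

**Theorem 3.2** (Robertson and Seymour [21]). *For every $p$ there is $f$ with the following property. Suppose that a graph has $p$ disjoint paths, and that a part of it is drawn in a disc without crossings, is attached only through the boundary, and contains no ends of the paths. If the disc has $f$ disjoint concentric cycles, then the paths can be rerouted, keeping their ends, to avoid everything inside the innermost cycle.*

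**Rerouting criteria.** We use constants $q\ll D_0\ll D\ll t_{\max}\ll w\ll\gamma$. Further constants are chosen when needed. The last three are a depth $L$, a distance $d$, and a length $c$. A path or cycle is *short* if its length is at most $c$.

Fix a disc or annulus $\Gamma_0$ of $R$ with no terminal or vortex in its interior. A disc may have up to two distinguished boundary nodes, called *lanes*. Lanes count as dead, and filling deletes them if they are real.

A *pattern* is a part of an obstruction cut off at no more than $3q$ ordered *roots*, considered up to subdivision and with the apices labelled. It is *realized* in a disc if it lies inside the disc, possibly using apices, with its roots in order on the boundary, and the roots have disjoint *tails* in $P$ outside the disc to $\partial\Gamma_0$. A part without roots may lie in a second disc, which the tails must also avoid. The order of the roots is cyclic, and records the positions of the lanes on the boundary.

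The *palette* of a disc $K$ is the set of patterns realized in subdiscs that touch the same lanes as $K$. For annuli we use subannuli, with roots on both boundaries. With $O(1)$ apices there are $O(1)$ palettes.

Nested discs or annuli $K\subseteq K^+$ touching the same lanes form a *collar* if each component of $K^+\setminus K$ satisfies two conditions. It contains $D$ disjoint concentric cycles, or lane-to-lane paths, of $P$. It is also crossed by $D$ disjoint paths of $P$ from $K$ to $\partial\Gamma_0$.

A *dam* consists of $D$ disjoint live paths between two sides of a rectangle, or of $D$ concentric live cycles. It is *linked* to a target if, after removing fewer than $D_0$ nodes, each of its intact paths is still connected to the target.

**Lemma 3.3.** *Suppose that an obstruction $M$ avoids the sides of at most three disjoint dams and has $O(1)$ active flaps in them. Then $M$ can be rerouted along the dams so that each has a parallel curve meeting $M$ in at most $q$ nodes. Through these nodes run disjoint subpaths of $M$ that cross $D_0$ dam paths on either side of the curve.*

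**Lemma 3.4.** *Let $(K,K^+)$ be a collar, and take a pattern in the palette of $K$. Suppose that disjoint paths of $P$ lead from outside $K^+$ to $K$, as many through each component of the collar as the pattern has roots on that side. Then a copy of the pattern in $K$ can be joined to their starts, in order, using only $K^+$ and these paths. In an annular component any cyclic shift can be prescribed.*

**Lemma 3.5** (transfer). *Let $S$ be a solution. Let $\Omega$ be a disc bounded by the outermost paths of at most three dams and by further paths, called banks. Let $\Delta$ be another disc, possibly empty, that avoids the dam paths. Suppose that:*

1. *beyond the dams, outside $\Delta$, there is a collar $(K,K^+)$ of mass zero that touches the same lanes as $\Omega$ (the mass of lanes is ignored);*
2. *each dam is linked to $K$ by live nodes of $\Omega\setminus\Delta$;*
3. *each dam is linked to $\partial\Gamma_0$ by nodes of $P$ that are neither in $\Delta$ nor beyond the dams;*
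4. *the palette of $K$ contains all patterns realized in $\Omega\cup\Delta$ with these lanes.*

*Then removing from $S$ any vertices located beyond the dams or inside $\Delta$, and filling the banks and $\partial\Delta$, gives a solution.*

**Lemma 3.6.** *Given a collar $(K,K^+)$ and $O(1)$ apices, one can compute in polynomial time a set that contains the palette of $K$ and is contained in the palette of $K^+$.*

These four lemmas are proved in Section 10.

## 4 Treewidth reduction

A *tube* of length $\ell$ is an annulus of a layout, without terminals or vortices, that contains $\ell$ disjoint concentric cycles of $P$ and is crossed by $D$ disjoint paths of $P$.

**Lemma 4.1.** *Given $k\ge0$ and a tube of sufficiently large length $(k+|A|+2)^{O(1)}$, one can find in polynomial time an edge $e$ with the following property. Every solution for $G-e$ with at most $k$ vertices in the tube becomes a solution for $G$ after exchanging these for at most as many vertices in the tube.*

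*Proof.* Divide the tube into many rings, each surrounded by its own collars and dams. For every $A'\subseteq A$ with $|A'|\le h$, give each ring two labels. The first says whether all of $A'$ has neighbors in the ring. The second is the set from Lemma 3.6 for the apices $A'$.

Choose a ring that, for each label separately, has $r$ rings with the same value on either side, where $r=O((k+1)^2)$ is sufficiently large. Only polynomially many rings fail this test. Divide the chosen ring again, and repeat a sufficiently large constant number of times.

At each level and for each $A'$, take $k+q+3$ nested windows around the chosen ring. Consecutive windows should differ on each side by $k+1$ rings with the same second label as the chosen ring. For each window, compute the maximum number of disjoint paths across it in $G-A$, capped at $k+q+1$. Two consecutive windows have the same value $\lambda$. Fix $\lambda$ disjoint paths across the larger one.

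We want an edge $e$ in the last chosen ring that preserves all these polynomially many values. An edge whose removal lowers one of them belongs to a minimum cut across a window. Such a cut is a closed curve of length $O(k+1)$, so it meets only $O(k+1)$ consecutive cycles. Take the last ring long enough that all such cuts through an edge of its middle cycle stay within one central window of it, which lies in all the other windows. Each of these cuts is then a minimum cut of the central window. Choose $e$ on the middle cycle but off a maximum linkage across the central window. All values are preserved, and we may take the fixed paths to avoid $e$.

Let $S$ be a solution for $G-e$. Let $A'$ be the set of apices outside $S$ with neighbors in the first chosen ring. Then $|A'|<h$, since otherwise $h$ of them and $h$ rings missed by $S$ give a $K_{h,h}$-minor. The second label for $A'$ is monotone along the chosen rings. At some level it therefore equals that of the enclosing ring.

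Use the two windows fixed for this level. Between them, $S$ misses a ring on each side together with its surroundings. Slight enlargements $K,K'$ of these two rings have the whole palette of the enclosing ring. Let $j$ be the number of fixed paths that $S$ misses between $K$ and $K'$.

Remove from $S$ all vertices between $K$ and $K'$. If $j\le q$, then $\lambda\le k+q$, so the smaller window has a cut of size $\lambda$; add all but $j$ of its vertices. The resulting set $S'$ is no larger than $S$.

Suppose that $S'$ leaves an obstruction $M$ in $G$. Apply Lemma 3.3 to dams just outside $K$ and $K'$. Between the two resulting curves, take a curve meeting $M$ in the minimum number $j'$ of nodes. Then $j'\le\min(j,q)$. This curve splits the enclosed part of $M$ into two patterns. Both have tails: by Menger's theorem the middle roots continue along $M$ to the outer curves, and from there the collars lead to the ends of the tube.

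Realize the two patterns in $K$ and $K'$. By Lemma 3.4, join them to the outer part of $M$, and to each other along $j'$ of the missed paths. This gives an obstruction avoiding $S$ and $e$, a contradiction. ∎

**Proposition 4.2.** *In expected polynomial time one can reject $(G,k)$, or compute an equivalent instance with the same $k$ and a tree decomposition of width $k^{O(1)}$.*

*Proof.* By [3, 8], we find either such a decomposition or a wall of any prescribed polynomial size. The flat wall theorem [15] takes a wall of size $O(t^{24}(t^2+r))$. In polynomial time it returns a $K_t$-minor, or $O(t^{24})$ apices and an $r$-subwall with a vortex-free layout in a disc. Take $t=h+k$. A clique minor lets us reject. Otherwise the subwall contains a long tube, so we delete the edge from Lemma 4.1 and repeat. ∎

## 5 Constructing a modulator

Given a tree decomposition of width $\omega$, the usual bottom-up greedy procedure either packs $r$ disjoint connected subgraphs with a given monotone property, or hits all of them with $r(\omega+1)$ vertices (see [14]).

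**Proposition 5.1.** *One can reject the instance, or reduce it to an equivalent one with disjoint sets $X,Y$ of size $k^{O(1)}$ such that:*

1. *$G-X$ has no obstruction;*
2. *$G-X-Y$ has $k^{O(1)}$ components;*
3. *every solution of size at most $k$ leaves fewer than $h$ vertices of $N(C)\cap X$, for each such component $C$.*

*Proof.* Apply the greedy procedure to obstructions to obtain $X$. For each $h$-set $Q\subseteq X$, apply it to the connected subgraphs of $G-X$ adjacent to all of $Q$. If there are $k+h$ disjoint ones, they witness that every solution meets $Q$. Otherwise add a hitting set to $Y$. This gives (1) and (3).

At most $h|Y|^h$ components have $h$ neighbors in $Y$, because $G-X$ excludes $K_{h,h}$. Mark these and the components that meet witnesses. For every $B\subseteq X\cup Y$ with $|B|\le 2h$, and every folio of $G[C\cup B]$ rooted at $B$, mark up to $O(k+|X|+|Y|)$ components $C$ with that folio. Delete the unmarked components.

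To see that this is safe, restore them one at a time. An obstruction avoiding a solution enters a restored component through fewer than $2h$ vertices, and it meets only $O(|X|+|Y|+1)$ components. Some marked component with the same folio avoids both the obstruction and the solution, and can be used instead. ∎

For each $A'\subseteq X$ with $|A'|<h$, the graph $G[C\cup Y\cup A']$ is a piece with terminals $Y\cup A'$.

## 6 Reducing the radial diameter

**Theorem 6.1** ([20, 6], algorithmic in [12]). *A $K_{2h}$-minor-free graph has a rooted tree decomposition, computable in polynomial time, with the following properties. Each bag, after removing $O(1)$ apices, is drawn in a surface of genus $O(1)$ with $O(1)$ vortices of width $O(1)$. Its intersection with the parent bag consists of apices. Its intersection with a child bag, apart from apices, lies in a vortex bag or consists of at most three vertices on the boundary of a disc. These discs can be taken internally disjoint from each other and from the drawing.*

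**Proposition 6.2.** *A piece with $k^{O(1)}$ terminals can be replaced in polynomial time by an equivalent piece that is a union of $k^{O(1)}$ pieces, sharing only terminals, each with $k^{O(1)}$ terminals. Each of them has a layout of its non-terminals with $O(1)$ apices such that:*

1. *$R$ can be cut open into a disc of perimeter and radius $k^{O(1)}$, with all terminals and vortex faces on its boundary;*
2. *$O(1)$ vertices are located at each node, independently of $c$;*
3. *only $O_c(1)$ vertices are located inside a short cycle of this disc.*

*Proof.* We first replace protrusions, as in [2]. Let $B$ be a set of $O(c)$ vertices, and let $W$ be the union of the terminal-free components of $G-B$. An optimal solution has at most $|B|$ vertices in $W\cup B$, because obstructions are connected and it could delete $B$ instead. For each folio, record the least number of deletions, up to $|B|$, that produces it. Replace $G[W\cup B]$ by a smallest graph with the same record. After exhaustive application, every such $W$ has size bounded in terms of $|B|$.

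Apply Theorem 6.1. Mark the root, a bag for each terminal, and all least common ancestors of marked bags. The parts between two marked bags have bounded boundary, hence bounded size. Declare their vertices terminals. Do the same with intersections of adjacent marked bags, with apices, and with parts attached only to apices.

The other unmarked parts become flaps or are absorbed into vortex bags. Merge flaps with the same single real vertex. Each marked bag now has a layout satisfying (2) and (3). Its components without terminals or vortices have bounded total size and are also made terminals.

Suppose that some annulus without terminals or vortices has a sufficiently large polynomial number of concentric cycles. Two distant short cycles around it would enclose a large protrusion. So a long part of it is a tube, and we apply Lemma 4.1 and start again.

Once this is impossible, each non-spherical surface has a non-contractible cycle of length $k^{O(1)}$. Indeed, face-width $\theta$ yields $\Omega(\theta)$ concentric cycles [17], and there are only $k^{O(1)}$ terminals. Cut along such a cycle, cap the holes, treat the caps as terminals, and repeat. The resulting spheres have diameter $k^{O(1)}$, since two distant nodes are separated by many concentric cycles.

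Thus $R$ has diameter $k^{O(1)}$. Cut it along $O(1)$ fundamental cycles of a breadth-first tree, along the tree paths to terminals and vortex faces, and along the edges from vortex faces to bags containing terminals. This gives (1). ∎

## 7 Solution preservers

**Proposition 7.1.** *For each piece in the union from Proposition 6.2, a preserver of size $k^{O(\log k)}$ can be computed in polynomial time.*

Number the $n$ vertices with the real ones last, and give the $i$-th vertex cost $1+2^{-i}/n$. Each scenario has a unique cheapest solution, and it has minimum size. Call it *canonical* if its size is at most $k$.

We maintain a set $Z$ containing all canonical solutions, starting with all vertices, and shrink it while $|Z|>k^{O(\log k)}$. Below, $S$ is an arbitrary canonical solution. The choices made by the algorithm never depend on $S$.

### 7.1 A homogeneous hierarchy

A *cell* is a face of a connected subgraph of the disc. It is an open disc, and we may cut it open along its boundary walk.

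**Lemma 7.2.** *Let a cell of perimeter $k^{O(1)}$ contain $N\ge (mk)^{O(1)}$ items, with $O(1)$ at each node. Then it has $m$ disjoint subcells, each with $N/(mk)^{O(1)}$ items, perimeter $k^{O(1)}$, and at most two corners on the old boundary. If these corners lie at different boundary nodes, no short path in the subcell joins them.*

*Proof.* Take a breadth-first forest rooted at the boundary. The remaining inner edges define a subcubic tree on the triangles. Choose many disjoint subtrees with comparable numbers of items, each attached to the rest by at most two edges. Discard those containing a boundary edge. Each remaining one is bounded by at most two edges and two forest paths, and each of these paths contains at most one root.

Among subcells with the same two distinct corners, at most two have a short path between them. Otherwise two such paths enclose a third subcell, contrary to Proposition 6.2(3). Discard these subcells too. ∎

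A *$t$-site* is a disc at distance more than $t$ from the lanes that is not enclosed by a cycle of length at most $\gamma^2$.

**Lemma 7.3.** *If $|Z|\ge(mk)^{O(1)}$, one can find a disc $\Gamma_0$ with at most two lanes, and an $m$-ary tree of depth $L$ of nested discs with root $\Gamma_1\subseteq\Gamma_0$, such that:*

1. *each disc has perimeter $k^{O(1)}$ and at least $m$ vertices of $Z$ located inside;*
2. *each disc touches all lanes, siblings are otherwise disjoint, and no short path joins two lanes;*
3. *every path avoiding the lanes from a disc to the boundary of its parent ($\Gamma_0$ for the root) is longer than $d$;*
4. *all discs have the palette of $\Gamma_1$;*
5. *for some $t\le t_{\max}$, each disc contains a $(3t+20D)$-site whose palette is maximal among those of $t$-sites in $\Gamma_1$.*

*Proof.* Iterate Lemma 7.2 to a much larger constant depth. On a branch $C_1\supseteq C_2\supseteq\cdots$, color each pair $i<j$ by two numbers: how many corners of $C_j$ lie on $\partial C_i$, and how many distinct nodes of the cut-open $\partial C_i$ they occupy. Both are at most two. By Ramsey's theorem, they are constant on a long subsequence.

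Cut its first cell open. All later cells touch its boundary in the same nodes, which become the lanes, and their boundaries meet nowhere else. Adding to a later cell the holes it encloses gives a disc that is still inside its predecessor. Keeping every $(d+2)$-th level gives (3).

For each disc, compute the set from Lemma 3.6. Also take a sufficiently long, rapidly increasing sequence of constants $t\le t_{\max}$. For each $t$, remove the nodes within distance $t$ of the lanes. Compute the sets from Lemma 3.6 for all remaining components that are not enclosed by a cycle of length $\gamma^2$, with their holes added. The resulting record has $O(1)$ possible values, so we may pass to levels with equal records.

There are only $k^{O(1)}$ possibilities for the selected levels, lanes, and record. Pruning the tree from the leaves upward makes them the same on all branches, at a polynomial loss in degree. Drop a few levels at the top and bottom, and choose siblings with different intermediate ancestors. This gives (1)–(4).

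Finally, two distant values of $t$ have the same family of sets. So the palette of each $t$-site in $\Gamma_1$ is contained in that of a much deeper site in every disc, which gives (5). Sites exist: thicken the part of a collar path that is far from the lanes. A cycle of length $\gamma^2$ around it would yield a short cycle around a disc or a short path between lanes. ∎

Take $m=k^{\Theta(\log k)}$ sufficiently large, and let $\Gamma$ be a child of $\Gamma_1$. Call the leaves of the tree *cores*.

### 7.2 Rooms

This subsection serves only the analysis. Start with the graph $H=\partial\Gamma$, and call its inner faces *rooms*. An *ear* of a room is a path through its interior with ends on its boundary. As long as some ear with at most $w$ live inner nodes splits a room into two rooms whose boundaries both have weight at least $\gamma$, add it to $H$. In the end:

> (E) Every ear with at most $w$ live inner nodes cuts off a disc whose boundary has weight less than $\gamma$.

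A split increases the total boundary weight by at most $2w+2$. Hence there are $k^{O(1)}$ rooms, and $H$ has $k^{O(1)}$ nodes.

A *corner* of $H$ is a node of degree at least three. A *segment* is a path between consecutive corners that does not run along $\partial\Gamma$. Each segment has weight at most $w+2$, so a room bounded only by segments has at least $50$ of them. By Euler's formula, a cycle of $b$ segments enclosing $r$ rooms has $b\ge44r+6$. Thus the graph of segments has girth at least $50$, and each of its subgraphs has at most $1.1$ edges per vertex. In particular,

$$|N(W)|\ge |W|/3\quad\text{for every set $W$ of corners off }\partial\Gamma. \tag{1}$$

A core is *untouched* if its grandparent, apart from the lanes, has mass zero and avoids $H$. Every higher disc of the tree contains an untouched core. A cycle of weight less than $\gamma$ that enters an untouched core stays in its grandparent and has length $O(\gamma)$, by Lemma 7.3(2) and (3).

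A room is *full* if it contains an untouched core that is not enclosed by a cycle of weight less than $\gamma$ in the closed room. Other rooms are *dry*.

**Lemma 7.4.** *Let $\rho$ be a full room.*

1. *If a path $Q\subseteq\Gamma$ outside $\rho$ encloses a subpath $J$ of $\partial\rho$ with the same ends, then $\operatorname{mass}(J)\le\operatorname{weight}(Q)+O(1)$.*
2. *Every path of weight at most $w/2$ that runs inside $\rho$ and ends on $\partial\rho$ has length $O(1)$.*
3. *If $\partial\rho$ meets the parent of a disc $z$ only in lanes and in at most one segment, then the part of $z$ inside $\rho$ has mass $O(1)$.*

*Proof.* We describe one construction, which also allows $Q=J$. Removing $J$ and the lanes from $\partial\rho$ leaves at most three arcs. An arc of weight less than $3\gamma$ becomes a bank. In any other arc, the initial and final parts of weight $\gamma$ become banks, and the middle is called a *shore*. The path $Q$ and the lanes are also banks.

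By (E) and duality, the two banks next to a shore are joined by $D$ disjoint live paths inside $\rho$. Choose them as close to the shore as possible, so that each of their nodes is joined to it by a path of weight at most $D$. These paths form a dam. Dams of different shores are disjoint, again by (E).

Consider a connected set with no node within weight $D$ of a shore. If it is not beyond the dams, then a shortest-path forest rooted at the shore provides an ear of weight at most $2D$ that cuts it off. The other side of that ear contains a bank. By (E), the set is enclosed by a cycle of weight less than $\gamma$. So the core witnessing fullness lies beyond the dams, together with its parent.

Each dam is linked to this core. Otherwise a cycle or ear of weight less than $D_0$ separates the core from the shore, and (E) contradicts fullness.

Suppose that a dam is not linked outward to $\partial\Gamma_0$. Then a path of length $O(D_0)$ between banks cuts it off. Make this path a bank and discard the dam. The enclosed disc stays in $\Gamma_1$ by Lemma 7.3(3).

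Lemma 3.5 now applies, with its last condition given by Lemma 7.3(4). Since $S$ has minimum size, the mass beyond the dams is at most $\operatorname{weight}(Q)+O(1)$. This proves (1).

For (2), let $J=Q$ be the end of the path. By (E), the path is not within weight $D$ of a shore. So it lies beyond the dams, and Observation 3.1 applies.

For (3), let $J=Q$ be the segment, or any boundary node if there is none. By (2), the part of $z$ inside $\rho$ is not within weight $D$ of a shore. If the segment meets $z$, this part is connected to $J$ and lies beyond the dams. Otherwise $z$ lies beyond the dams or inside a cycle of weight less than $\gamma$. In the last case apply Lemma 3.5 without dams, using an untouched core in $z$. ∎

**Lemma 7.5.** *The interior of any disc $\Delta\subseteq\Gamma$ has mass at most $\operatorname{weight}(\partial\Delta)+O(1)$.*

*Proof.* We may assume that this weight is at most $k$. Declare all nodes of $\Delta$ dead and construct rooms anew. Take a core whose grandparent is missed by $S$, by $\partial\Delta$, and by the new room boundaries outside $\Delta$. If it lies in $\Delta$ or inside a cycle of weight less than $\gamma$, apply Lemma 3.5 without dams. Otherwise its room is full. Repeat the preceding construction with $J$ a single node and $\Delta$ as the second disc, allowing outward cuts to run along $\partial\Delta$. ∎

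### 7.3 Three paths cannot stay apart

Let $\delta>0$ be a small constant and $\tau$ a large multiple of $\log k$. Write $u^+=\max(u,0)$.

**Lemma 7.6.** *For a disc $z$ of the tree and $\ell=k^{O(1)}$, one can find a child $z'$ with the following property. Take at most six paths of length at most $\ell$ from inside $z'$ to $\partial z$. Then there is a cell $C$ between $z'$ and $z$ such that, if path $i$ first reaches $\partial C$ after $t_i$ steps:*

1. *path $i$ has a subpath $B_i$ outside $C$ of length at most $\delta(t_i-\tau)^+$;*
2. *among any three of the $B_i$, two are joined in $z\setminus C$ by a path no longer than either of them.*

*Proof.* We construct cells $z=C_0\supseteq C_1\supseteq\cdots$, using the children of $z$ as items in Lemma 7.2. A new boundary cuts only $k^{O(1)}$ children, which we discard.

Fix boundary nodes $p_1,p_2,p_3$ of the current cell and lengths $s_1\le s_2\le s_3\le\ell$. Call a subcell $C$ *bad* for this choice if there are paths $B_i$ outside $C$, from $\partial C$ to $p_i$ and of length at most $s_i$, such that for $i<j$ the path $B_j$ avoids the ball of radius $s_i$ around $p_i$ in $z\setminus C$. Breadth-first search tests this.

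Only $O(\ell)$ subcells are bad for one choice. Otherwise there are three whose paths avoid all three subcells. Let $V_i$ be the union of their $i$-th paths. It is connected, and it lies in the ball around $p_i$ with respect to each of the three subcells. So $V_1,V_2,V_3$ are disjoint. With the three subcells they form a planar $K_{3,3}$-minor, which is impossible.

There are $k^{O(1)}$ choices, so we can pass to a subcell that is never bad and retains a $k^{-O(1)}$ fraction of the children. Do this $O(\log k)$ times, and let $z'$ be a surviving child.

For a given path, let $t(j)$ be the first time it reaches $\partial C_j$. The inequality $t(j-1)-t(j)>\delta(t(j)-\tau)^+$ holds for only $\tau+O(\log\ell)$ indices. Hence for some $j$ it fails for all six paths. Take $C=C_j$. Let $B_i$ run from the last visit to $\partial C_j$ before $\partial C_{j-1}$ up to the first visit to $\partial C_{j-1}$. Then (2) holds because $C_j$ is not bad. ∎

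Call such a child *calm*, and let $x$ be a calm child of $\Gamma$.

**Lemma 7.7.**

1. *Each component of $H$ in the interior of $x$ meets at most $22$ segments. In particular, $x$ contains no room.*
2. *Let a cycle $O\subseteq x$ touch $\partial x$ only in lanes, have weight $a$, and meet $p$ segments outside the lanes. Then $O(a+p+1)$ of its edges lie on boundaries of full rooms that are outside it.*

*Proof.* We begin with two facts about a connected subgraph $W$ of $x$ that has weight $a$, meets $p$ segments, and touches $\partial x$ only in lanes.

First, if $H$ has six paths from $W$ to $\partial\Gamma$, disjoint except at their starts, then it has six such paths with $O(p+\log k)$ segments each. This remains true if they must start in distinct prescribed parts of $W$. To see it, construct them by shortest augmentations. Suppose that the current paths have $b$ corners. By (1), once the search has reached more than a large multiple of $b+p$ corners, it grows by a constant factor per step until it reaches $\partial\Gamma$. So each augmentation has $O(b+p+\log k)$ segments.

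Second, apply Lemma 7.6 to six such paths. Since the Ramsey number $R(3,3)$ is six, three of the $B_i$ are pairwise joined. Let $t$ be the least of their values $t_i$. The three paths then meet a connected subgraph outside $C$ with at most $3\delta(t-\tau)^+$ edges. They are disjoint, so $t>\tau$.

Together with $W$ and this subgraph, two of the paths enclose the third. The enclosing cycle has weight $O(a+p+\log k+\delta t)$. The enclosed path has mass $\Omega(t)-O(p+\log k)$. By Lemma 7.5 and the choice of $\delta$ and $\tau$, all other enclosed mass is at most

$$O(a+p+1)-\Omega(\tau). \tag{2}$$

For (1), take a minimal connected set $W$ of corners and segments that is incident with more than $22$ segments. If five corners separated it from $\partial\Gamma$, then by (1) there would be at most $15$ corners on its side, incident with at most $22$ segments. So six paths exist. In the two facts we need count only the $O(1)$ segments contained in $W$. Then (2) is negative, a contradiction. A room in $x$ would have at most two components of boundary off the lanes, hence fewer than $50$ segments.

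For (2), divide the cycle into $24$ arcs with equally many of the counted edges, and select every other arc. Apply Menger's theorem in $H$ outside the cycle, with each selected arc contracted to a source.

Suppose that there are six paths from different arcs. The outer face of the configuration above meets the cycle between two consecutive paths only. So a whole unselected arc is enclosed, and (2) bounds its length by $O(a+p+1)$.

Otherwise there is a cut of at most five corners or arcs. Take a selected arc not in the cut. Let $K$ be the part of $H$ outside the cycle that can be reached from this arc without passing through the cycle or the cut. By (1), it meets $O(p+1)$ segments. By Lemma 7.5, only $O(a+p+1)$ counted edges are enclosed by the outer boundary of $O\cup K$.

Along the rest of the arc, the adjacent room can change only at the cut or at a lane. So $O(1)$ rooms occur, and each full one contributes $O(a+1)$ edges by Lemma 7.4(1). ∎

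### 7.4 Avoiding the dry rooms

In each dry room, cover the untouched cores by discs with boundary weight less than $\gamma$, minimizing their total number of triangles. Call these discs *islands*.

Islands have disjoint interiors. If two overlapped, then one of their two differences would have boundary weight less than $\gamma$, by posimodularity, and its components could replace that disc. No untouched core is cut in this process, because a cycle enclosing a core is not short. Each island boundary has large mass, so planarity bounds the number of islands by $O(k)$.

Let $N$ consist of the island boundaries and the segments between a full and a dry room. It has size $k^{O(1)}$. Let $U$ be the interior of the union of the dry rooms, minus the closed islands.

**Lemma 7.8.** *One can find a grandchild $y$ of $x$ whose interior avoids $N$ and $U$ for every canonical solution.*

*Proof.* For a cell $C$, let $n(C)$ count the nodes and edges of $N$ inside it. Start with a child of $x$ and use its children as items. We find a subcell $C'$ with a $k^{-O(1)}$ fraction of the items and $n(C')\le(1-\varepsilon)n(C)$, for a constant $\varepsilon>0$. After $O(\log k)$ steps, any surviving item avoids $N$. It contains an untouched core, so it also avoids $U$.

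*Choosing $C'$.* Take a subcell $C_1$ of $C$ from Lemma 7.2, and split it into polynomially many subcells, called sinks. Find a maximum set of disjoint paths of $R$ from $\partial C_1$ into the sinks, each stopping in the first sink it enters. Remove the entered sinks from the list and repeat.

The number of paths is at most $|\partial C_1|$ and never increases. So it stays constant for more rounds than our bound on $|N|$. Let $Y$ be a minimum cut in the first of these rounds. Every path system in these rounds passes through all of $Y$.

Let $C_2$ be a sink that was never entered. A cycle with nodes in $Y$ bounds a disc $\Lambda\supseteq C_2$. Take $C'$ inside $C_2$ by Lemma 7.2. Put $s=n(C)-n(C')$ and assume that $n(C')>0$.

*The boundary of $\Lambda$.* One of the systems ends only in sinks that avoid $N$, and hence avoid $U$. Each of its paths through $Y\cap U$ must later meet $N$, and does so outside $C_2$. Therefore $\partial\Lambda$ has $O(s+1)$ nodes in $U\cup N$.

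*Strands.* A *strand* is a maximal part of an island boundary inside $\Lambda$, or a component of the full–dry segments inside $\Lambda$. Let $p\ge1$ be their number. Each has weight $O(1)$, by Lemma 7.7(1).

Only $O(s)$ strands have an edge outside $C'$. Any other strand is a whole island boundary or joins the two corners of $C'$ on $\partial C_2$, so it has more than $c$ edges. Hence

$$p=O(s+n(C')/c).$$

*The length of the strands.* If two islands touch, the stretch between their first and last contact has length $O(1)$, by Lemma 7.5 applied to the outer boundary of their union. The same holds for an island and a full room, by Lemma 7.4(1). By Euler's formula, these contacts account for $O(p)$ edges, and the strands divide $\Lambda$ into $O(p)$ regions.

Every other edge of a strand bounds a component $W$ of $U\cap\Lambda$. The boundaries of these components have total weight $O(s+p)$. They also meet $O(s+p)$ segments in total. Indeed, a component of $H$ inside $\Lambda$ that meets them has at most $22$ segments, and either contains a strand or ends on $\partial\Lambda$ in $U\cup N$. By the girth bound, at most one component has all its ends in lanes.

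Edges between $W$ and islands are bounded by Lemma 7.5, applied to the outer boundary of their union. Edges between $W$ and full rooms lie on the outer cycle of $W$, because $x$ contains no room. They are bounded by Lemma 7.7(2).

Summing over $W$ gives $n(C')=O(s+p)$. The hidden constants do not depend on $c$, so for large $c$ we get $n(C')=O(s)$, as required. ∎

### 7.5 The solution is a piecewise cheapest path

If $y$ lies in an island, its mass is $O(1)$ by Lemma 7.5. Otherwise all rooms meeting it are full. After replacing $y$ by a child, we have the following.

> (C) A cycle in $y$ made of $b$ arbitrary edges and parts of at most two components of $H\cap y$ has length $O(b+1)$.

Here components are taken off the lanes. To prove (C), note that each component of $H$ inside the cycle ends on it. By Lemma 7.7(1), they divide its disc into regions whose boundaries have total weight and segment count $O(b+1)$. Apply Lemma 7.7(2) to each region.

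Choose $y\supseteq x_0\supseteq x_1\supseteq\dots\supseteq x_r$, each a calm child of the previous disc, where $r$ is a large constant.

**Lemma 7.9.** *At most one segment $e$ meets $x_2$ outside the lanes. It crosses each $x_i\setminus x_{i+1}$, for $i\ge1$, at most twice. The mass of $x_3\setminus e$ is $O(1)$.*

*Proof.* A corner inside $x_0$ would give three paths to $\partial y$. By Lemma 7.6, two of them close a cycle of length at least $2t$ with at most $\delta(t-\tau)^+$ further edges. This contradicts (C), or the girth bound if no further edge is needed.

Suppose that two components of $H$ inside $x_i$ enter $x_{i+1}$. Each gives two paths to $\partial x_i$. As above, the two paths of the first component are not joined in Lemma 7.6. So both paths of the second component are joined to the first component. This again yields a cycle that contradicts (C) or the girth bound.

The last statement is Lemma 7.4(3). ∎

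Fix a large constant $t'\gg\gamma$. Call a node of $e\cap x_3$ *special* if it is live, within distance $t'+2$ of a lane, or within distance two of a location of $S$ off $e$. By (C) and Lemma 7.9, there are $O(1)$ special nodes.

Let $R^\circ$ be the subgraph of $x_3$ on the real vertices and non-central faces at distance more than $t'$ from the lanes. The cost of a path in $R^\circ$ is that of its real vertices.

**Lemma 7.10.** *Let $\sigma\subseteq e\cap x_4$ be a path with ends in $R^\circ$. Suppose that $e$ continues on both sides for a sufficiently large constant number of steps, and that neither $\sigma$ nor these continuations contain a special node. Then the vertices of $S$ located on $\sigma$ are exactly the real vertices of a cheapest path in $R^\circ$ between its ends.*

*Proof.* Each damaged flap on $\sigma$ can be bypassed through at most one new real vertex, which is cheaper than an inner vertex of the flap. So if the claim fails, $R^\circ$ has a strictly cheaper path. One of its excursions $Q$ from $e$ is then cheaper than the part of $\sigma$ that it skips.

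Let $J$ be the subpath of $e$ between the ends of $Q$, and let $\rho$ be the full room on the other side of $e$. By Lemma 7.4(1), $J$ extends beyond $\sigma$ by only $O(1)$ nodes. We show that the vertices located on inner nodes of $J$ can be replaced by the real vertices of $Q$, which contradicts canonicity.

Choose a long dead subpath of $e$ on each side of $J$, far from $J$ along $e$. Call these two paths *margins*. By (C), they are far from each other and from $J$ in $R$. They are also far from $Q$. Otherwise a part of $Q$ and a path of bounded length would bypass both $J$ and a long further stretch of $e$, contrary to Lemma 7.4(1).

Call the part of $\partial\rho$ outside the margins and the stretch between them the shore. It contains the lanes. An ear of weight at most $t+D$ from the shore to that stretch has length $O(1)$ by Lemma 7.4(2). It therefore ends on $e$ and skips a margin, contrary to (C).

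Hence $t+D$ disjoint live paths join the margins inside $\rho$. Take them closest to the shore, and use the last $D$ as a dam. The dam, the two stretches of $e$ leading to $J$, and $Q$ bound a disc $\Omega$ at distance more than $t$ from the lanes.

Take the site $K$ from Lemma 7.3(5) in the core witnessing that $\rho$ is full. It has an annular collar of mass zero that is not within weight $t+D$ of the shore. No cycle of weight less than $\gamma$ in $\rho$ encloses $K$. Such a cycle would either enclose the core, or enter it and have length $O(\gamma)$.

The site lies beyond the dam. Otherwise an ear of weight at most $2(t+D)$ separates it from $J$. By (E), the side containing $J$ and a margin then has boundary weight less than $\gamma$. This contradicts Lemma 7.4(1) for the room across $e$.

The dam is linked to $K$. A separating ear of small weight either leaves a margin on its side of weight less than $\gamma$, which we have just excluded, or joins the two margins. In the latter case Lemma 7.4(2) contradicts their distance.

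The dam is also linked outward. A small cut would give a path of length $O(D_0)$ from a margin to the other margin, to $Q$, or to a lane, or it would give a cycle of that length around $K$. None of these exists.

Finally, $\Omega$ is a $t$-site containing $K$, so by maximality they have the same palette. Apply Lemma 3.5. The banks avoid the lanes and are dead outside $Q$, so filling them costs at most the cost of $Q$. ∎

### 7.6 Marking

*Proof of Proposition 7.1.* We compute a set of $k^{O(1)}$ vertices that contains the part of every canonical solution inside $x_r$. Substituting it for the vertices of $Z$ located there makes $Z$ smaller.

Suppose first that there are no lanes and that $e$ misses $x_{r/2}$ or does not exist. Then $x_{r/2}$ has mass $O(1)$. So a later band contains a dam around $x_r$, and this dam is linked outward and to an untouched core, since a small cut would be a short cycle. By Lemma 3.5, $S$ has no vertex inside $x_r$.

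Otherwise, choose a band $x_i\setminus x_j$ with $5<i<j<r/2$, spanning many levels, such that neither it nor the neighboring levels contain a special node or a location of $S$ off $e$. By Lemmas 7.9 and 7.10, the part of $S$ in the band comes from $O(1)$ cheapest paths determined by boundary nodes of the discs. There are only $k^{O(1)}$ possibilities for it, and we try them all.

By the same lemmas, the part of $S$ inside $x_j$ is the restriction of a union of $O(1)$ cheapest paths and $O(1)$ vertices. Enumerate all such *candidates* of size at most $k$. There are $n^{O(1)}$ of them.

Next we construct a bounded interface near a cycle $\partial x_l$ in the middle of the band. Call the following *objects*: the ends of the lanes in the band, and the components of $e$ in $x_{l-2}\setminus x_{l+2}$ that come within distance $d/2$ of this cycle. There are $O(1)$ objects, by Lemma 7.9.

Whenever the cycle comes within distance $d/2$ of an object repeatedly, shortcut it through that object. Without lanes, keep the resulting closed walk that winds an odd number of times around $x_j$. We obtain a separator between $x_j$ and the outside of $x_i$. It consists of parts of objects, $O(d)$ further nodes, and $O(1)$ paths at distance more than $d/2$ from all objects.

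Let $I_l$ be the union of these last paths. Let $Y_l$ consist of the apices, the real vertices at the further nodes and their flaps, and the lanes and vortex bags at which the separator ends. Thus $|Y_l|=O(1)$.

If an obstruction has no active flap near level $l$, it can be rerouted to avoid $I_l$. Indeed, choose a range of radii in which the neighborhoods of the $O(1)$ paths do not merge. This surrounds them with disjoint families of many live concentric cycles. These cycles cross neither $e$ nor a lane, so they bound discs in the band, and Theorem 3.2 applies.

Fix more well-separated levels $l$ than an obstruction can have active flaps. The *type* of a candidate lists, for each $l$, a folio rooted at $Y_l$. It is the folio of the graph inside the separator after deleting $I_l$, the candidate, and the guessed vertices of the band. There are $O(1)$ types. Keep the cheapest candidate of each.

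Replace the candidate used by $S$ with the kept one of its type. If an obstruction appeared, we could reroute it off some $I_l$ and use the equality of folios to obtain an obstruction avoiding $S$. So the new set is a solution. It is no more expensive, so it equals $S$. The kept candidates have $k^{O(1)}$ vertices in total. ∎

## 8 Compressing the undeletable part

The following is an algorithmic, slightly weaker form of the bound on representatives in [1].

**Lemma 8.1.** *A $K_{2h}$-minor-free graph with $b$ terminals can be replaced in polynomial time by a graph of size $b^{O(1)}$ on the same terminals. The replacement preserves the existence of an obstruction after attaching any graph to the terminals and deleting any of them.*

*Proof.* In a graph excluding a fixed minor, one can find a tree decomposition of width $O(r)$ or a wall of size $r$ [4, 5, 8]. Take $r$ to be a large multiple of $\sqrt b$.

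A wall yields a flat subwall of proportional size with $O(1)$ apices [15]. It contains a long tube of constant length without terminals. Delete the edge given by Lemma 4.1 with $k=0$, and start again.

Otherwise, choose $O(\sqrt b)$ bags, closed under least common ancestors, that split the graph into $O(\sqrt b)$ parts with $O(\sqrt b)$ terminals and boundary vertices each. Recurse on the parts. When the boundary has constant size, substitute a smallest graph with the same folio. The size satisfies
$$f(b)\le O(b)+O(\sqrt b)\,f(O(\sqrt b)),$$
so $f(b)\le b\log^{O(1)}b$. ∎

## 9 Wrapping up

*Proof of Theorem 1.1.* Apply Propositions 4.2 and 5.1. For each component $C$ and each $A'\subseteq X$ with $|A'|<h$, process the piece $G[C\cup Y\cup A']$ by Propositions 6.2 and 7.1. The union of the resulting preservers is a preserver, because we can exchange a solution in one part at a time. Compress the piece by Lemma 8.1, with the preserver as its terminal set.

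We obtain $k^{O(1)}$ graphs of size $k^{O(\log k)}$, and ask for the following choices:

- a set $S_0\subseteq X\cup Y$;
- for each $C$, a set $A'_C\subseteq X$ of size less than $h$ that contains $(N(C)\cap X)\setminus S_0$;
- a set of preserver vertices in the compressed piece for each pair $(C,A'_C)$.

At most $k$ vertices may be deleted in total. The union of $G[X\cup Y]$ and the chosen pieces must have no obstruction after the deletions.

A solution of the original instance gives such choices, by Proposition 5.1(3) and by replacing the pieces one at a time. A replacement may delete more terminals but never restores one, so the sets $A'_C$ remain valid. Reversing the replacements proves the converse.

The new question is in NP and has size $k^{O(\log k)}$. Since $\mathcal F$-Minor-Free Deletion is NP-complete [16], it reduces in polynomial time to an instance of that problem of size $k^{O(\log k)}$. The hierarchy in Section 7 is built only when the piece is larger than it, so all steps take polynomial time. ∎

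## 10 Rerouting criteria

*Proof of Lemma 3.3.* In each dam, keep a long run of consecutive paths with no active flap between them. Reroute $M$ within its union with these paths, keeping the edges at branch vertices, so as to minimize the number of its edges off the dams.

Suppose that more than $q$ disjoint subpaths of $M$ cross $q$ consecutive dam paths. For large $q$ their union contains a large grid minor, and hence many concentric cycles around a further cycle. That cycle has an edge off the dams. Theorem 3.2 reroutes $M$ to avoid this edge, a contradiction.

By duality, every window of $q$ consecutive dam paths therefore has a parallel curve meeting $M$ in at most $q$ nodes. Take $q+2$ nested windows, each extending the previous one by $D_0$ paths on both sides. Two consecutive windows have the same minimum. Use a minimum curve in the smaller one, and the disjoint subpaths given by Menger's theorem in the larger one. ∎

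*Proof of Lemma 3.4.* Realize the pattern in $K$ and stop its tails at $\partial K^+$. Consider one component of the collar, with $j$ roots. A set of fewer than $j$ nodes misses a tail, one of the given paths, and a collar cycle or lane-to-lane path that meets both. So Menger's theorem gives $j$ disjoint connections in their union. They avoid the region containing the pattern, so planarity preserves their order.

In an annular component, the cycles and crossing paths contain a concentric cylindrical grid minor with $j+1$ columns and many rows. Moving one path at a time into the free column produces any cyclic shift. Join both sides to this grid by the same application of Menger's theorem. ∎

*Proof of Lemma 3.5.* Suppose that the new set leaves an obstruction $M$. Set aside its part in $\Delta$, which is attached only through apices, and apply Lemma 3.3. The resulting curves and the banks bound a disc. The part of $M$ in this disc and in $\Delta$ is a pattern with $j\le3q$ roots. It contains all vertices of $M\cap S$.

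Remove fewer than $j$ nodes, and also the $O(1)$ nodes of active flaps. Some crossing subpath from Lemma 3.3 remains intact, and it meets an intact dam path on each side of its curve. By conditions (2) and (3) and Menger's theorem, the roots have disjoint live paths inward to $K$ and disjoint tails outward to $\partial\Gamma_0$. Excursions across a curve can be shortcut along intact dam paths.

By (4), the pattern belongs to the palette of $K$. The inward paths have the order of the roots, including their position relative to the lanes. Lemma 3.4 replaces the pattern by a copy in $K$. The resulting obstruction avoids $S$, a contradiction. ∎

*Proof of Lemma 3.6.* In each component of the collar, take $3q$ disjoint crossing paths with as few edges as possible off the collar cycles or lane-to-lane paths. A minimum-cost flow finds them. The argument for Lemma 3.3, with larger constants, gives a curve in the middle of the collar and $3q$ disjoint paths that meet it once each and extend far on both sides.

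Return all patterns that occur inside the curves with their roots at these crossing points. They can be read from a folio. Each has tails, by Menger's theorem in the outer half of the collar, and so belongs to the palette of $K^+$. Conversely, Lemma 3.4 in the inner half joins any pattern in the palette of $K$ to the crossing points. ∎

## 11 Conclusion

Hitting any finite family of connected minors admits an exact kernel of size $k^{O(\log k)}$. The logarithm in the exponent arises only in Lemmas 7.6 and 7.8, each of which makes $O(\log k)$ selections with a polynomial loss. Polynomial versions of these two lemmas would give a polynomial kernel with no other change.

Connectivity of the forbidden graphs is used to construct the modulator and to replace protrusions. Removing this assumption remains open.
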